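\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\def\p{\partial}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[First integrals with prescribed projection and support]{First integrals with prescribed projection and support in the presence of conjugate points}
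\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a compact real-analytic non-trapping manifold of dimension at least three, with strictly convex boundary and arbitrary conjugate points. We show that every solenoidal symmetric tensor is the projection of a first integral of the geodesic flow, with the optimal loss of half a derivative. The first integrals can be supported in a given open invariant set exactly when every covector is conormal to a geodesic of that set. On surfaces with interior conjugate points the existence statement is false.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with first integrals of a geodesic flow whose polynomial part in the velocity is given in advance. Paternain and Zhou \cite{PZ} proved that on a simple manifold their existence is equivalent to solenoidal injectivity of the geodesic ray transform. We construct them on manifolds with conjugate points, with the best possible regularity, and we determine which sets of geodesics can carry them.

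Let $(M,g)$ be a compact connected $n$-dimensional manifold with strictly convex boundary. We assume that it is \emph{non-trapping}: every geodesic reaches $\p M$ in finite time. Let $SM$ be the unit sphere bundle, $\p_+SM$ its incoming boundary and $X$ the geodesic vector field. A symmetric $m$-tensor $w$ gives the function $\ell_mw(x,v)=w_x(v,\dots,v)$ on $SM$, and the \emph{geodesic ray transform} $I_mw$ collects the integrals of $\ell_mw$ along geodesics. The adjoint of $\ell_m$ is the projection
\[
L_mf(x)=\int_{S_xM}f(x,v)\,v^{\otimes m}\,dv .
\]
We write $d$ for the symmetrized covariant derivative and $\delta$ for the divergence; terms involving them are absent when $m=0$. A tensor is \emph{solenoidal} if $\delta u=0$. This is the case for $u=L_mf$ whenever $Xf=0$. Sobolev spaces on $M$ and $SM$ consist of restrictions from a larger manifold.

The main theorem of \cite{PZ} says that the following are equivalent when $M$ is \emph{simple}, that is, when in addition it has no conjugate points.
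\begin{enumerate}
\item[(A)] $I_m$ is injective on smooth solenoidal tensors.
\item[(B)] Each solenoidal $u\in L^2$ is $I_m^*\varphi$ with $\varphi\in H^{-1}(\p_+SM)$.
\item[(C)] Each solenoidal $u\in L^2$ is $L_mf$ with $f\in H^{-1}(SM)$ and $Xf=0$.
\item[(D)] Each smooth solenoidal $u$ is $I_m^*\varphi$, where $\varphi$ has a smooth invariant extension to $SM$.
\item[(E)] Each smooth solenoidal $u$ is $L_mf$ with $f\in C^\infty(SM)$ and $Xf=0$.
\end{enumerate}
For $m=0,1$, (E) goes back to \cite{PU,DU}. Statement (A) has recently been proved on all simple manifolds \cite{TT}, so all five hold there.

The passage from (A) to (E) rests on $I_m^*I_m$ being a pseudodifferential operator. Conjugate points add Fourier integral terms to it \cite{SU12,HU}, and in two dimensions they cause singularities to cancel \cite{MSU,HK}. For $n\ge3$, stable inversion is known under a convex foliation condition \cite{UV,SUV}, under restrictions on the conjugate locus \cite{SU12,HU}, and when each covector is conormal to a geodesic \emph{without conjugate points} \cite{SU08,FSU}. The last two papers, which allow partial data, are the closest to ours. We use their notion of completeness but drop the condition on conjugate points.

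\begin{Definition}
A relatively open flow-invariant set $\cU\subset SM$ is \emph{complete} if for all $x\in M$ and $\xi\in T_x^*M$ there is $(x,v)\in\cU$ with $\xi(v)=0$.
\end{Definition}

We call $(M,g)$ \emph{real-analytic} if it is a smooth domain in an open real-analytic Riemannian manifold. Supports of distributions are taken to be closed in $SM$.

\begin{Theorem}\label{main}
Let $(M,g)$ be a compact real-analytic non-trapping manifold with strictly convex boundary and $n\ge3$. Let $m\ge0$, and let $\cU\subset SM$ be open and invariant. The following are equivalent:
\begin{enumerate}
\item $\cU$ is complete;
\item for every $s\in\mathbb R$ and every solenoidal $m$-tensor $u\in H^s$ there is $f\in H^{s-1/2}(SM)$ with
\begin{equation}\label{problem}
Xf=0,\qquad L_mf=u,\qquad \supp f\subset\cU;
\end{equation}
\item for every smooth solenoidal $u$, \eqref{problem} has a solution in $C^\infty(SM)$;
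\item for every smooth solenoidal $u$, \eqref{problem} has a solution in $\bigcup_kH^{-k}(SM)$.
\end{enumerate}
When they hold, a smooth solenoidal tensor whose integrals along the geodesics of $\cU$ vanish is zero.
\end{Theorem}

The exponent in (2) is optimal, since the projection of an invariant $f\in H^\sigma$ belongs to $H^{\sigma+1/2}_{loc}$. The set $\cU$ may be very thin, and its geodesics may have any number of conjugate points.

\begin{Corollary}\label{cor}
On a manifold as in Theorem \ref{main}, statements {\rm(A)--(E)} hold for every $m$. In {\rm(C)} one can take $f\in H^{-1/2}(SM)$. In {\rm(C)} and {\rm(E)} one can take $f$ supported in a set of arbitrarily small Liouville measure, independent of $u$.
\end{Corollary}

The restriction $n\geq 3$ is needed: we show that (E) fails on every surface with interior conjugate points. Analyticity is essential to our method, and we do not decide whether (A) implies (E) for non-analytic metrics when $n\ge3$.

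The proof starts from the observation that a singularity at $(x,\xi)$ can only be cancelled by a singularity at a conjugate point. We attach an integer to each singularity and show that a cancelling pair for which it is least survives when the geodesic is rotated inside $\xi^\perp$. This remains true after the geodesic has left $\cU$. As $n\ge3$, we can rotate $v$ to $-v$, and repeated rotation produces a trapped geodesic. We run this argument on microfunctions to get uniqueness, and on weak limits of sequences to get the sharp estimate.

Several tools are borrowed. The transport of modules in Section 4 follows the theory of regular singularities of Kashiwara and Oshima \cite{KO}. The weak limits refine the defect measures of G\'erard \cite{Ge} and Tartar. Gaining regularity by averaging long compositions of flows is familiar from \cite{CNSW}. The use of an analytic solenoidal gauge is due to Stefanov and Uhlmann \cite{SU05}.

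Section 2 decomposes the ray transform microlocally. Section 3 introduces the two settings, and Section 4 proves a propagation result valid in both. Section 5 rules out cancellation. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 6, and Section 7 treats surfaces.

\section{Preliminaries}

Write $M=\{\varrho\le0\}$, where $\varrho$ has positive definite Hessian in a collar of $\p M$. Let $M_1$ be a slightly larger domain whose boundary is analytic, strictly convex and contained in the collar. Then $M_1$ is non-trapping, and a geodesic that leaves $M$ does not come back.

The oriented geodesics of $M_1^{int}$ form an open subset $\cG$ of the closed analytic manifold $\p SM_1$. Let $\varpi:SM_1^{int}\to\cG$ and $\pi:SM_1^{int}\to M_1^{int}$ be the projections. On compactly supported tensors set $I=\varpi_*\ell_m$. By Santal\'o's formula $I^*=L_m\varpi^*$.

Let $\cP=S^*\cG$. We denote by $\cO$ the sheaf of analytic functions on $\cP$, and by $\cH$ the sheaf of real analytic Hamiltonians homogeneous of degree one. Each $q\in\cH$ induces a vector field $\theta_q$ on $\cP$. A submodule $\cI\subset\cH_p$ is \emph{involutive} if it is closed under Poisson brackets. It then extends to a coherent involutive sheaf near $p$. This sheaf is invariant under the flows of its sections, because its generators satisfy a linear ODE along them.

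Let
\[
Z=\{(x,v,\xi):\ (x,v)\in SM_1^{int},\ \xi\in S_x^*M_1,\ \xi(v)=0\}.
\]
For $z=(x,v,\xi)\in Z$ there is a unique $\eta$ with $\pi^*\xi=\varpi^*\eta$ at $(x,v)$. Let $\kappa(z)\in\cP$ be its ray. A point $p\in\cP$ is a geodesic with a nonzero normal Jacobi field, up to a positive factor, and $\kappa^{-1}(p)$ corresponds to the zeros of that field. We call these the \emph{sheets} over $p$. They are finite in number and ordered along the geodesic.

The \emph{fibre} of $z$ is the sphere $\{(x,v',\xi)\in Z\}\cong S^{n-2}$. It contains $\bar z=(x,-v,\xi)$. If $z,z'$ lie over the same point, then so do $\bar z,\bar z'$, in the opposite order.

We say that an identity involving a tensor $w$ holds \emph{near $p$} if it holds in two senses: modulo distributions whose analytic wave front set misses $p$, and, as an identity of operators acting on $w$, modulo operators that are microlocally smoothing at $p$.

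Let $B$ be a small simple ball centred at $x$, with ray transform $I_B$, and let $\chi\in C_c^\infty(B^{int})$ equal $1$ near $x$. For $z=(x,v,\xi)$, let $F_z=F_z(w)$ be $I_B(\chi w)$ near the geodesic through $(x,v)$, regarded as a distribution near $\varpi(x,v)\in\cG$. The rules for wave front sets under pull-back and push-forward \cite[\S\S8.2, 8.5]{Ho} give the following.
\begin{itemize}
\item Near $\kappa(z)$, $F_z$ is independent of $B$ and $\chi$. It vanishes there if $x\notin\supp w$ or if $w=d\beta$.
\item Let $p'$ be close to $\kappa(z)$. Near $p'$ we have $F_z=F_{z'}$ if there is a sheet $z'$ over $p'$ close to $z$, and $F_z=0$ if there is none.
\item Near any $p$,
\begin{equation}\label{sum}
Iw=\sum_{\kappa(z)=p}F_z .
\end{equation}
\end{itemize}
The operator $I_B$, with or without a smooth weight, maps $H^s_{c}$ to $H^{s+1/2}_{c}$ (see \cite{HU}). By a partition of unity so does $I$.

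\begin{Lemma}\label{equations}
Let $z\in Z$ and $p=\kappa(z)$.

{\rm(a)} A neighbourhood of $z$ is embedded by $\kappa$ as a submanifold of codimension $n-2$. Its ideal $\cI_z\subset\cH_p$ is involutive, and along it the fields $\theta_q$, $q\in\cI_z$, span the tangent spaces to the images of the fibres.

{\rm(b)} There are analytic microdifferential operators $A_\alpha$ of order $0$ and $R_2,\dots,R_{n-1}$ of order $1$ such that near $p$
\[
F_z=\sum_\alpha A_\alpha G_\alpha,\qquad R_aG_\alpha=0 .
\]
Here $G_\alpha$ is a weighted local transform of the component $w_\alpha$, and the principal symbols of the $R_a$ generate $\cI_z$.
\end{Lemma}

\begin{proof}
Take an analytic function $t$ near $x$ with $dt(v)>0$. Together with coordinates $y$ on $\cG$ it gives coordinates $(y,t)$ on $SM_1$. A frame $Y_1,\dots,Y_{n-1}$ of vertical vector fields has no $\p_t$ component, and $Z$ is defined by $\eta(Y_a)=0$ for all $a$. The fields $\p_t$, $Y_a$, $[\p_t,Y_a]$ span the tangent space. We may therefore assume $\p_t\eta(Y_1)\ne0$ at $z$. Eliminating $t$ gives the embedding and its codimension. On the cone over $Z$ the symplectic forms of $T^*\cG$ and $T^*M_1$ have the same pull-back, whose kernel is tangent to the fibres and has dimension $n-2$. This proves (a).

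Put $U_\alpha=\pi^*w_\alpha$. Then $Y_aU_\alpha=0$, and $F_z=\sum\int b_\alpha\chi U_\alpha\,dt$ with analytic $b_\alpha(y,t)$. Let $G_\alpha=\int\chi U_\alpha\,dt$. Since the symbol of $Y_1$ has a simple zero in $t$, the division theorem \cite[Ch.~II, \S2.2]{SKK} gives, near the covector $\varpi^*\eta$,
\[
Y_a=Q_aY_1+R_a(y,D_y),\qquad b_\alpha=Q_\alpha'Y_1+A_\alpha(y,D_y).
\]
Hence $R_aU_\alpha=0$ and $b_\alpha U_\alpha=A_\alpha U_\alpha$ there. This covector is the only one that contributes to the integrals at $p$, and $R_a,A_\alpha$ commute with integration in $t$. This proves (b).
\end{proof}

\begin{Lemma}\label{elliptic}
{\rm(a)} If $\delta w=0$ and each $F_z(w)$ is microlocally analytic at $\kappa(z)$, then $w$ is analytic in $M_1^{int}$.

{\rm(b)} Let $w_\nu\in H^s$ be supported in a fixed compact subset of $M_1^{int}$, with $w_\nu\to0$ and $\delta w_\nu\to0$ in $H^{s-1}$. If, for every $z$, $F_z(w_\nu)\to0$ in $H^{s+1/2}$ microlocally at $\kappa(z)$, then $w_\nu\to0$ in $H^s$. The limits may be taken along an ultrafilter.
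\end{Lemma}

\begin{proof}
The operator $I_B^*I_B$ is an analytic pseudodifferential operator of order $-1$ (see \cite[\S3]{SU05}; the proof does not depend on $m$). Up to a constant, its symbol is the quadratic form
\[
w\mapsto|\xi|^{-1}\int_{S_xM\cap\xi^\perp}|w(v,\dots,v)|^2\,dv .
\]
This is positive definite on the kernel of the symbol of $\delta$. So the system $(I_B^*I_B,\delta)$ has a left parametrix, in both the analytic and the smooth calculus. Finally, $I_B^*I_B(\chi w)$ is determined microlocally at $(x,\xi)$ by the $F_z$ with $z$ in the fibre over $(x,\xi)$.
\end{proof}

\section{Microfunctions and weak limits}

We describe two settings. Each consists of an involutive sheaf $\cI\subset\cH$ on an open subset of $\cP$, sheaves of rings $\cA\to\cR$, elements $D_q\in\cR$ for $q\in\cI$, and a sheaf $\cC$ of left $\cR$-modules. In both, the following hold.
\begin{enumerate}
\item[(P1)] $\cR$ is generated by $\cA$ and the $D_q$, and $[D_q,\cA]\subset\cA$. The $\cA$-module $\cR_1=\cA+\sum\cA D_q$ is locally finitely generated and closed under commutators. The stalks of $\cA$ and $\cR$ are Noetherian.
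\item[(P2)] $\cA$ is coherent, and finitely generated $\cA$-submodules of finitely presented $\cR$-modules are coherent.
\end{enumerate}

\subsection{Microfunctions}
Here $\cI=\cH$. The ring $\cR=\cE$ consists of the analytic microdifferential operators, $\cA=\cE(0)$ of those of order at most zero, and $D_q$ is any operator with principal symbol $iq$. The sheaf $\cC$ is that of microfunctions, so the class of a distribution is supported on its analytic wave front set.

Besides (P1) and (P2), we use the following classical facts \cite[Ch.~II]{SKK}, \cite[\S1]{KO}, \cite[Ch.~I]{Sch}.
\begin{itemize}
\item A coherent $\cE(0)$-module $\cL$ with $\cE(-1)\cL=\cL$ is zero.
\item Near a point where $q=0$ and $\theta_q\neq0$, a quantized contact transformation turns $D_q$ into $\p_t$ modulo $\cE(0)$.
\item For a square matrix $A$ over $\cE(0)$, there is locally an invertible matrix $V$ over $\cE(0)$ with $[\p_t,V]=-VA$.
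\item The support of a microfunction solution of $\p_tu=0$ is a union of $t$-lines.
\end{itemize}

\subsection{Weak limits}
Fix a free ultrafilter on $\mathbb N$; limits in $\nu$ are taken along it. Operators act on $L^2(\p SM_1)$, and functions are identified with half-densities by means of the analytic volume form. The \emph{microsupport} of a bounded sequence is the complement of the set of points at which it is microlocally bounded in $C^\infty$. For $q\in\cI$, let $D_q$ be a skew-adjoint classical operator which, in the region under consideration, has principal symbol $iq$ and subprincipal symbol zero.

Let $U$ be an open set on which $\cI$ has finitely many generators. Define $\cS(U)$ as the space of sequences $\phi_\nu$ with microsupport in $U$ such that all sequences
\[
D_{q_1}\cdots D_{q_k}\phi_\nu\qquad(k\ge0,\ q_j\in\cI)
\]
are bounded in $L^2$. It is enough to test this on generators. Let $\cS_0(U)$ be the subspace on which they are all bounded in $H^1$. Operators of order zero preserve $\cS(U)$ and act on $\cS(U)/\cS_0(U)$ through their principal symbols. On this quotient the symbol calculus gives, for real $a$,
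\begin{equation}\label{relations}
[D_q,a]=\theta_qa,\qquad [D_q,D_r]=D_{\{q,r\}},\qquad D_{aq+r}=aD_q+\tfrac12\theta_qa+D_r .
\end{equation}
Let $\cC(U)=\cC^{\cI}(U)$ be the space of all antilinear functionals on $\cS(U)/\cS_0(U)$. Microlocal partitions of unity show that this is a sheaf. The operators above act on it by taking adjoints, and \eqref{relations} remains true.

We take $\cA=\cO$, and we let $\cR$ be generated by $\cO$ and symbols $D_q$ subject to \eqref{relations}. The graded ring of a stalk of $\cR$ is a finitely generated commutative $\cO_p$-algebra, which gives (P1).

For (P2), choose generators $q_a$ of $\cI$ and generators of their relations. Then $\cR$ is a quotient of the free $\cO$-module on the words in the $D_{q_a}$. The kernel is generated by sections defined on one fixed neighbourhood: the relations depend on arbitrary germs of functions only through differential operators, so polynomial germs suffice. A finitely presented $\cR$-module has the same form. Now (P2) follows from Oka's coherence theorem and the local stationarity of increasing chains of coherent subsheaves.

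Let $w_\nu$ be bounded in $H^s$, supported in a fixed compact subset of $M_1^{int}$, and convergent to zero in $H^{s-1}$. Let $E=(1+\Delta)^{1/2}$, where $\Delta$ is the Laplacian of an analytic metric on $\p SM_1$. After a cutoff, the sequence
\[
F_{z,\nu}=E^{s+1/2}F_z(w_\nu)
\]
is bounded in $L^2$ and tends to zero in $H^{-1}$. Thus $\phi\mapsto\lim\langle F_{z,\nu},\phi_\nu\rangle$ is a section of $\cC^\cI$ near $\kappa(z)$, for every $\cI$. We denote it again by $F_z$. For $\cI=0$, its germ is zero if and only if $F_{z,\nu}\to0$ in $L^2$ microlocally at $\kappa(z)$.

Conjugation by $E^{s+1/2}$ changes $R_a$ by an operator of order zero with analytic principal symbol. Lemma \ref{equations} therefore has two consequences. First, $D_qF_{z,\nu}$ is microlocally bounded in $L^2$ for $q\in\cI_z$. Second, in either setting:
\begin{equation}\label{finite}
\parbox{0.85\textwidth}{\emph{If $\cI_z\subset\cI$, then $F_z$ lies in a finitely generated $\cA$-submodule of $\cC_{\kappa(z)}$ that is stable under $D_q$ for all $q\in\cI_z$.}}
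\end{equation}
The next lemma will let us assume $\cI_z\subset\cI$ for all the sheets that matter.

\begin{Lemma}\label{enlarge}
Let $p=\kappa(z)$, and let $\cJ\subset\cH_p$ be the smallest involutive module containing $\cI$ and $\cI_z$. If $F_z\ne0$ in $\cC_p^{\cI}$, then $F_z\ne0$ in $\cC^{\cJ}_p$.
\end{Lemma}

\begin{proof}
Let $q_1,\dots,q_l$ generate $\cI$, let $q_{l+1},\dots,q_k$ generate $\cI_z$, and put $D_j=D_{q_j}$. A \emph{word} is a family of unitary operators $W(t)=e^{t_1D_{j_1}}\cdots e^{t_LD_{j_L}}$, with $t$ small. By Egorov's theorem $\p_{t_a}W=WP_a(t)$, where $P_a(t)$ has principal symbol $ir_a(t)$. Here $r_a(t)\in\cJ$ is the transport of $q_{j_a}$ by the flows of the letters to its right.

\emph{Step 1: long words generate $\cJ$.} Let $\mathfrak m$ be the maximal ideal at $p$. The transports of the $q_j$ by words with arbitrarily small parameters span the finite-dimensional space $\cJ/\mathfrak m\cJ$. Indeed, their span contains their derivatives in the parameters, hence all iterated brackets of the $q_j$. Choose finitely many pairs $(q_j,W_i)$ that give a spanning set, and concatenate the blocks $W_i^{-1}e^{0\cdot D_j}W_i$. Each block equals the identity. So we get a word and a parameter value for which the $r_a$ span $\cJ/\mathfrak m\cJ$. Any word containing this one as a subword has the same property.

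For such a word, write the $r_a(t)$ in terms of a minimal system of generators of $\cJ$, with analytic coefficients. Some maximal minor $\Xi(t,\rho)$ of the coefficient matrix satisfies $\Xi(\cdot,\rho)\not\equiv0$ for every $\rho$ near $p$. Where $\Xi\ne0$, the $r_a(t)$ generate $\cJ$.

\emph{Step 2: positivity.} Let $V$ be an arbitrarily small neighbourhood of $p$. Put $F_\nu=QF_{z,\nu}$, where $Q$ is microsupported in $V$ and microlocally equal to the identity near $p$. By hypothesis there is a sequence $\phi_\nu$ with $\lim\langle F_\nu,\phi_\nu\rangle\ne0$ and with $\phi_\nu$ and $D_j\phi_\nu$ bounded for $j\le l$. Also $D_jF_\nu$ is bounded for $j>l$.

Let $A_j=\int h(t)e^{tD_j}dt$, where $h\ge0$ is smooth, even, of integral one and supported in $(-\epsilon,\epsilon)$. These are self-adjoint contractions, and
\[
\langle A_1\cdots A_kF_\nu,\phi_\nu\rangle=\langle A_{l+1}\cdots A_kF_\nu,A_l\cdots A_1\phi_\nu\rangle=\langle F_\nu,\phi_\nu\rangle+O(\epsilon).
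\]
So for small $\epsilon$, the positive operator $T=(A_1\cdots A_k)^*A_1\cdots A_k$ satisfies $\lim\langle TF_\nu,F_\nu\rangle>0$. By Jensen's inequality the same holds for $T^N$. For a fixed large $N$ we have $T^N=\int H(t)W(t)\,dt$, where $H$ is smooth with small support and $W$ is a word as in Step 1.

\emph{Step 3: a test sequence for $\cJ$.} Let $\mu$ be the defect measure of $F_\nu$, defined by $\int a\,d\mu=\lim\langle\Op(a)F_\nu,F_\nu\rangle$. For smooth $b(t,\rho)$ supported in a fixed compact set, let
\[
\Theta(b)=\lim\int\langle W(t)\Op(b(t,\cdot))F_\nu,F_\nu\rangle\,dt .
\]
The Cauchy--Schwarz inequality gives $|\Theta(b)|\le C\|b\|_{L^2(dt\otimes\mu)}$, and Step 2 gives $\Theta(H\otimes1)>0$. The set $\{\Xi=0\}$ is $dt\otimes\mu$-null by Fubini's theorem. Hence $\Theta(b)\ne0$ for some $b$ compactly supported in $\{\Xi\ne0\}$.

Consider sequences of the form $\psi_\nu=\int W(t)B(t)F_\nu\,dt$, where $B(t)$ is a smooth family of operators of order zero microsupported in $\supp b$. They are bounded in $L^2$. For $e\in\cJ$, the symbol of $W^{-1}D_eW$ lies in $\cJ$, so
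\[
D_eWB=W\Big(\sum_aP_aB_a+B'\Big)=\sum_a(\p_{t_a}W)B_a+WB'
\]
with $B_a,B'$ of the same kind as $B$, up to smoothing terms. Integrating by parts in $t$, we see that $D_e\psi_\nu$ is a sequence of the same form. Now take $B=\Op(b)$. Then $Q^*\psi_\nu$ belongs to the space $\cS(V)$ of $\cJ$, and it pairs nontrivially with $F_z$.
\end{proof}

\section{A propagation result}

We work in either setting. For $q\in\cI_p$, an element $u$ of an $\cR_p$-module is \emph{$q$-finite} if $\sum_k\cA_pD_q^ku$ is finitely generated. Equivalently, $u$ is killed by a monic polynomial in $D_q$ with coefficients in $\cA_p$. If a finitely generated $\cA_p$-module $\cL$ is stable under $D_q$, then so is $\cR_1\cL$, by (P1). Hence the $q$-finite elements form an $\cR_p$-submodule.

For a finite set $\fh\subset\cI_p$, a module is \emph{$\fh$-finite} if all its elements are $q$-finite for all $q\in\fh$. This property passes to submodules, quotients, sums and extensions.

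\begin{Definition}
An $\cR_p$-module $\mathsf M$ has \emph{type} $(\fh_j)_{j\in J}$, with $J$ finite, if there are submodules $\mathsf M^S$, $S\subset J$, increasing with $S$, such that $\mathsf M^\emptyset=0$, $\mathsf M^J=\mathsf M$, and $\mathsf M^S/\mathsf M^{S\setminus j}$ is $\fh_j$-finite whenever $j\in S$.
\end{Definition}

Types pass to submodules and quotients. A direct sum has the type obtained by listing the members of both types.

\begin{Lemma}\label{refine}
Suppose $\mathsf M$ has types $(\fh_j)_{j\in J}$ and $(\fk_a)_{a\in J'}$, and let $i\in J$. Then $\mathsf M$ has the type obtained from the first by replacing $\fh_i$ with the family $(\fh_i\cup\fk_a)_{a\in J'}$.
\end{Lemma}

\begin{proof}
Let $\mathsf M^S$ and $\mathsf N^{S'}$ be the two systems of submodules. For $S\subset J\setminus i$ and $S'\subset J'$ put
\begin{equation}\label{cube}
\mathsf M^{S,S'}=\mathsf M^S+(\mathsf M^{S\cup i}\cap\mathsf N^{S'}).
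\end{equation}
The quotient $\mathsf M^{S,S'}/\mathsf M^{S,S'\setminus a}$ is a subquotient of both $\mathsf M^{S\cup i}/\mathsf M^S$ and $\mathsf N^{S'}/\mathsf N^{S'\setminus a}$. The quotient $\mathsf M^{S,S'}/\mathsf M^{S\setminus j,S'}$ is the sum of a quotient of $\mathsf M^S/\mathsf M^{S\setminus j}$ and a subquotient of $\mathsf M^{S\cup i}/\mathsf M^{(S\setminus j)\cup i}$.
\end{proof}

\begin{Lemma}\label{transport}
Let $q$ be a section of $\cI$ on $U$, and let $c\subset U$ be an integral curve of $\theta_q$ from $p$ to $p'=\Phi(p)$, where $\Phi$ is the flow map. Let $\cM$ be a finitely generated submodule of a finitely presented $\cR$-module on $U$, with $q$-finite stalks. There is a bijection $\tau:\cM_{p'}\to\cM_p$, natural in $\cM$ and semilinear over an isomorphism $\cR_{p'}\to\cR_p$, with these properties.
\begin{enumerate}
\item[(i)] For $r\in\cI_{p'}$, it takes $r$-finite subquotients to $(r\circ\Phi)$-finite subquotients.
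\item[(ii)] If $r$ is a section of $\cI$ on all of $U$, it takes $r$-finite subquotients to $r$-finite subquotients.
\item[(iii)] It takes the kernel at $p'$ of any morphism $\cM\to\cC$ into its kernel at $p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that $\theta_q\ne0$ on $c$. By compactness $\cM$ is generated near $c$ by a coherent $D_q$-stable $\cA$-module $\cL$. So it is the union of the coherent $D_q$-stable modules $\cR_1^k\cL$. In the microfunction setting, if $q\ne0$ on $c$ then $\cE(-1)\cL=\cL$, so $\cM=0$ along $c$. In all other cases we subdivide $c$ and assume that $D=D_q$ satisfies $[D,a]=\p_ta$ on $\cA$, in coordinates in which $\Phi$ is a translation in $t$. For microfunctions this may change $D_q$ by a term of order zero, which does not affect $q$-finiteness.

Call a section \emph{flat} if it is killed by $D$. Let a coherent $\cA$-module carry such an operator $D$, and let $e$ be a column of local generators, with $De=Ae$. If $V$ is invertible and $\p_tV=-VA$, then $Ve$ is a column of flat generators. The sheaf of relations among them is coherent and stable under $\p_t$. By the same argument it is generated by rows independent of $t$. Thus the module has locally a presentation independent of $t$. Since $\p_t$ is surjective on $\cA$, every flat section is represented by a row independent of $t$. So the flat sections form a locally constant sheaf on $c$, and hence a constant one.

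Apply this to each $\cR_1^k\cL$. We obtain a natural bijection $\tau$, which continues flat sections along $c$ and translates coefficients in $\cA$. Every $D$-stable $\cA$-submodule of a stalk is generated by flat sections.

The ring $\cR$ is generated by $\cA$ and by first order elements that commute with $D$ and are invariant under translation. For $\cE$ these are the coordinate derivatives. For weak limits they are the $D_r$ with $\{q,r\}=0$; such $r$ generate $\cI$, by the argument just given. These elements preserve flat sections, so they commute with $\tau$. This gives semilinearity and (i).

For (ii), let $e$ be any section of $\cM$ along $c$. Near each point, $\sum_k\cA D^ke$ is coherent and $D$-stable. Hence $\tau$ maps its stalk at $p'$ onto its stalk at $p$. It follows that, for any $D$-stable $\cA$-submodule $\mathsf B\subset\cM_{p'}$,
\begin{equation}\label{ucp}
e_{p'}\in\mathsf B\quad\Longrightarrow\quad e_p\in\tau\mathsf B .
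\end{equation}
Suppose that $\mathsf B_2/\mathsf B_1$ is an $r$-finite subquotient of $\cM_{p'}$. Let $e\in\mathsf B_2$ be flat, and continue it along $c$. For some $l$, all the sections $D_r^ke$ lie in $\mathsf B_1+\cR_1^l\cL$ at $p'$. By \eqref{ucp} they lie in $\tau\mathsf B_1+\cR_1^l\cL$ at $p$. So $e_p$ is $r$-finite modulo $\tau\mathsf B_1$. Such elements generate $\tau\mathsf B_2$, which proves (ii).

For (iii), the kernel is generated by flat sections. It is therefore enough to know that a solution of $Du=0$ in $\cC$ along $c$ that vanishes at $p'$ also vanishes at $p$. For microfunctions this was recalled in Section 3.1. For weak limits, let $\phi$ be a test sequence microsupported near $p$, and choose $T$ so that $e^{TD}\phi$ is microsupported near $p'$. Then
\[
\phi=e^{TD}\phi-D\int_0^Te^{tD}\phi\,dt .
\]
By Egorov's theorem and the invariance of $\cI$, both $e^{TD}\phi$ and the integral are test sequences. Hence $u(\phi)=0$.
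\end{proof}

Let $\Lambda$ be a germ at $p$ of an analytic submanifold of $\cP$. We say that $\fh$ \emph{leaves} $\Lambda$ if some $\theta_q$, $q\in\fh$, is not tangent to this germ. Define
\[
\cN_\Lambda=\{u\in\cC_p:\ \cR_pu\text{ has a type all of whose members leave }\Lambda\}.
\]
This is a submodule of $\cC_p$. It is zero when $\Lambda$ is the germ of $\cP$.

We need the theorems of Nagano \cite{Na} and Chow. They say that the fields $\theta_q$, $q\in\fh$, have an \emph{orbit} at $p$, which is the smallest germ of analytic submanifold to which they are all tangent. Moreover, every point of the orbit close to $p$ is reached from $p$ by a broken integral curve that stays close to $p$.

\begin{Proposition}\label{propagation}
Let $u$ be a section of $\cC$ near $p$, and let $\Lambda\ni p$ be an analytic submanifold. Assume that $u_p\in\cN_{\Lambda'}$ for every germ $\Lambda'$ at $p$ with $\dim\Lambda'<\dim\Lambda$. Then, for all $p'\in\Lambda$ close to $p$,
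\[
u_{p'}\in\cN_\Lambda\iff u_p\in\cN_\Lambda .
\]
\end{Proposition}

\begin{proof}
Any type of $\mathsf M=\cR_pu_p$ spreads to a neighbourhood, as follows. Since $\cR_p$ is Noetherian, there is a finitely presented sheaf $\cM$ on a neighbourhood $U$ with stalk $\mathsf M$ at $p$, and a morphism from $\cM$ onto $\cR u$. Let $\cM^S$ be generated by generators of $\mathsf M^S$. The type is expressed by finitely many inclusions and monic equations, and these hold throughout $U$ if it is small. We also take $\Lambda$ connected and closed in $U$. By analyticity, a field that is not tangent to $\Lambda$ at one germ is not tangent at any germ. This proves the implication from right to left.

For the converse, suppose that $u_{p'}\in\cN_\Lambda$ for points $p'\in\Lambda$ arbitrarily close to $p$. Call $\fh$ \emph{full} if its orbit at $p$ is $\Lambda$. We claim that $\mathsf M$ has a type in which each member is full or leaves $\Lambda$. Start with the type whose only member is the empty set. A member that is neither full nor leaves $\Lambda$ has an orbit $\Lambda'$ of smaller dimension than $\Lambda$. Since $u_p\in\cN_{\Lambda'}$, Lemma \ref{refine} replaces it by finitely many members whose orbits have larger dimension than $\Lambda'$. This process terminates, which proves the claim.

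Among such types choose one, $(\fh_j)_{j\in J}$, with the fewest full members. Suppose that some $\fh_i$ is full. Spread the type to $U$. Choose $p'\in\Lambda$ with $u_{p'}\in\cN_\Lambda$ and joined to $p$ in $U$ by a broken integral curve of the fields of $\fh_i$. The composition $\Phi$ of the corresponding flows maps the germ of $\Lambda$ at $p$ to its germ at $p'$. Applying Lemma \ref{transport} on each piece gives maps $\tau$ for the sheaves
\[
\cM^{S\cup i}/\cM^S,\qquad S\subset J\setminus i .
\]

The module $\cR_{p'}u_{p'}$ has a type $(\fk_a)_{a\in J'}$ whose members leave $\Lambda$. Let $\mathsf N^{S'}\subset\cM_{p'}$ be the preimages of its submodules. Thus $\mathsf N^{J'}=\cM_{p'}$, and $\mathsf N^\emptyset$ is the kernel of $\cM_{p'}\to\cC_{p'}$. Define $\cM^{S,S'}_{p'}$ by formula \eqref{cube}. Then define $\mathsf M^{S,S'}\subset\mathsf M$ by
\[
\mathsf M^S\subset\mathsf M^{S,S'}\subset\mathsf M^{S\cup i},\qquad \mathsf M^{S,S'}/\mathsf M^S=\tau\big(\cM_{p'}^{S,S'}/\cM_{p'}^S\big).
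\]
By naturality these submodules increase with $S$ and $S'$, and the largest is $\mathsf M$. We check the remaining conditions for a type.
\begin{itemize}
\item By (iii), $\mathsf M^{\emptyset,\emptyset}$ lies in the kernel of $\mathsf M\to\cC_p$. Hence it is zero.
\item For $a\in S'$, the quotient $\mathsf M^{S,S'}/\mathsf M^{S,S'\setminus a}$ is $(\fk_a\circ\Phi)$-finite, by (i) and the proof of Lemma \ref{refine}.
\item For $j\in S$, the quotient $\mathsf M^{S,S'}/\mathsf M^{S\setminus j,S'}$ is an extension of
\[
\mathsf M^{S,S'}\big/\big(\mathsf M^S+\mathsf M^{S\setminus j,S'}\big)
\]
by a quotient of the $\fh_j$-finite module $\mathsf M^S/\mathsf M^{S\setminus j}$. The displayed module is the image under $\tau$ of the corresponding subquotient of $\cM^{S\cup i}_{p'}/\cM^S_{p'}$, which is $\fh_j$-finite by the proof of Lemma \ref{refine}. Since $\fh_j$ is defined on all of $U$, (ii) shows that the displayed module is $\fh_j$-finite. So the extension is too.
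\end{itemize}
We have replaced $\fh_i$ by the sets $\fk_a\circ\Phi$, all of which leave $\Lambda$. This contradicts minimality. Hence there is no full member, and $u_p\in\cN_\Lambda$.
\end{proof}

\section{Absence of cancellation}

Let $n\ge3$. Fix a compact set $K\subset M_1^{int}$ and an open set $\cV\subset\cG$ such that every covector over $K$ is conormal to a geodesic of $\cV$.

\begin{Theorem}\label{nocancel}
{\rm(a)} If $\supp w\subset K$ and $Iw=0$ on $\cV$, then the microfunction $F_z(w)$ vanishes at $\kappa(z)$ for every $z$.

{\rm(b)} Let $w_\nu$ be as in Section 3.2, with $\supp w_\nu\subset K$. If $Iw_\nu\to0$ in $H^{s+1/2}_{loc}(\cV)$, then $F_z=0$ in $\cC^{0}_{\kappa(z)}$ for every $z$.
\end{Theorem}

\begin{proof}
Suppose that the conclusion fails. Consider pairs $(p,\cI)$ with $\cI\subset\cH_p$ involutive. A \emph{move} transports a pair by the flow of a Hamiltonian that is analytic along the integral curve from $p$ and whose germ lies in $\cI$. A pair is \emph{live} if $F_z\ne0$ in $\cC_p$ for some sheet $z$ over $p$.

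\emph{Step 1: choice of the modules $\cI$.} We find a set $\mathcal X$ of pairs that is closed under moves, contains a live pair, and satisfies
\begin{equation}\label{saturated}
(p,\cI)\in\mathcal X,\quad \kappa(z)=p,\quad F_z\ne0\text{ in }\cC_p\quad\Longrightarrow\quad\cI_z\subset\cI .
\end{equation}
In case (a) take all the pairs $(p,\cH_p)$. In case (b) start from a live pair $(p_0,0)$. If finitely many moves lead to a pair $(p,\cI)$ for which some $(p,\cJ)$ with $\cJ\supsetneq\cI$ is live, pass to $(p,\cJ)$ and repeat. Pulling the modules back by the flows gives a strictly increasing chain in the Noetherian module $\cH_{p_0}$. So the process stops at some live pair. Let $\mathcal X$ consist of the pairs reached from it by moves. Lemma \ref{enlarge} gives \eqref{saturated}.

\emph{Step 2: minimal labels.} A \emph{label} is a triple $(p,\cI,\Lambda)$, where $(p,\cI)\in\mathcal X$ and $\Lambda$ is a germ of analytic submanifold at $p$. A sheet $z$ over $p$ is \emph{active} for the label if $F_z\notin\cN_\Lambda$. Some label has an active sheet: take a live pair and $\Lambda=\cP$. From now on we only consider labels whose dimension $\dim\Lambda$ is the least for which this happens. Active sheets have their base points in $K$.

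Let $z$ be active. By \eqref{saturated} and \eqref{finite}, $\cI_z\subset\cI$ and $F_z$ is $q$-finite for each $q\in\cI_z$. So $\cR_pF_z$ has the type with single member $\{q\}$. Since $F_z\notin\cN_\Lambda$, the field $\theta_q$ is tangent to $\Lambda$.

\emph{Step 3: rotation.} The fibre of $z$ is connected because $n\ge3$. By Lemma \ref{equations}(a), any of its points is reached by a path $z(t)$ whose image $p(t)=\kappa(z(t))$ is a broken integral curve of Hamiltonians in $\cI_{z(t)}$. Transport the label by these flows, which preserve the ideals $\cI_{z(t)}$. By Step 2, each Hamiltonian used belongs to the transported $\cI$ and is tangent to the transported $\Lambda$. Hence the transported pairs lie in $\mathcal X$. Locally in $t$, the labels are the germs along $p(t)$ of one sheaf $\cI$ and one submanifold $\Lambda$.

Fix $t$ and let $t'$ be close to it. By compactness, each sheet over $p(t')$ with base point in $K$ is close to a sheet over $p(t)$. By minimality, Proposition \ref{propagation} applies to $F_{z'}$ for each sheet $z'$ over $p(t)$. So an active $z'$ has exactly one nearby sheet over $p(t')$, and that sheet is active. An inactive $z'$ has no active sheet nearby. It follows that $z(t)$ is active for all $t$, and that \emph{the numbers of active sheets ahead of $z(t)$ and behind $z(t)$ do not depend on $t$.}

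\emph{Step 4: a trapped geodesic.} Rotate an active sheet until its geodesic lies in $\cV$. There \eqref{sum} gives $\sum F_z=0$ in $\cC_p$. Since $\cN_\Lambda$ is a submodule, a second sheet is active.

Let $Z_+$ be the set of sheets that, for some label, are active and have an active sheet ahead of them. Define $Z_-$ in the same way, with ``behind'' in place of ``ahead''. We have just shown that these sets are nonempty. By Step 3 they are unions of fibres.

Let $z\in Z_+$. There is $z_1\in Z_-$ ahead of $z$, over the same point. Then $\bar z_1\in Z_-$, so there is $z_2\in Z_+$ behind $\bar z_1$. Now $\bar z_2\in Z_+$ lies over $\kappa(z)$ and ahead of $z_1$. Thus every element of $Z_+$ has another one ahead of it over the same point of $\cP$. This is impossible, since on a non-trapping manifold there are only finitely many sheets over a point.
\end{proof}

\section{Proof of Theorem \ref{main}}

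Embed $M_1$ in a closed Riemannian manifold $\widehat M$. Let $\dot H^\sigma$ be the space of tensors in $H^\sigma(\widehat M)$ supported in $M$, and let $\dot{\mathcal D}'=\bigcup_\sigma\dot H^\sigma$. The space $\dot H^{-s}$ is dual to $H^s(M)$, and tensors in $C_c^\infty(M^{int})$ are dense in it.

Assume that $\cU$ is complete. The set $\widetilde\cU=\cG\setminus\varpi(SM\setminus\cU)$ is open, and $\varpi^{-1}(\widetilde\cU)\cap SM=\cU$. Every covector over $M_1^{int}$ is conormal to a geodesic of $\widetilde\cU$. Over $M$ this is the hypothesis. Outside $M$ there is a conormal direction tangent to the level set of $\varrho$, because $n\ge3$, and its geodesic misses $M$.

Choose $\chi\in C_c^\infty(M_1^{int})$ equal to $1$ near $M$, and put $K=\supp\chi$. By compactness there is a real $\psi\in C_c^\infty(\widetilde\cU)$ such that Section 5 applies to $K$ and $\cV=\{\psi\ne0\}$.

\begin{Lemma}\label{unique}
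If $w\in\dot{\mathcal D}'$ and $\psi Iw=0$, then $w=d\beta$ with $\beta\in\dot{\mathcal D}'$.
\end{Lemma}

\begin{proof}
Solve the Dirichlet problem $\delta d\beta_1=\delta w$ on $M_1$ \cite[\S3.3]{Sh}, and put $w'=w-d\beta_1$. Then $F_z(w')=F_z(w)$ near $\kappa(z)$. By Theorem \ref{nocancel}(a) and Lemma \ref{elliptic}(a), $w'$ is analytic in $M_1^{int}$. If $m=0$ this gives $w=0$, so let $m\ge1$. Outside $M$, $\beta_1$ is analytic by ellipticity, and $w'=-d\beta_1$.

Let $\Psi_t$ be the geodesic flow. For $(x,v)\in SM_1^{int}$, choose $t\ge0$ so that the backward geodesic from $\Psi_{-t}(x,v)\in SM_1^{int}$ misses $M$. Set
\[
h(x,v)=\int_{-t}^0\ell_mw'(\Psi_r(x,v))\,dr-\ell_{m-1}\beta_1(\Psi_{-t}(x,v)).
\]
Since $X\ell_{m-1}=\ell_md$, this is independent of $t$. So $h$ is analytic and $Xh=\ell_mw'$.

On the open set where $t=0$ is allowed we have $h=-\ell_{m-1}\beta_1$. The range of $\ell_{m-1}$ is the kernel of a polynomial in the vertical Laplacian. By analytic continuation, $h=\ell_{m-1}\beta_2$ everywhere for some tensor $\beta_2$, and $d\beta_2=w'$. That open set meets the unit sphere at each point outside $M$, so $\beta_2=-\beta_1$ outside $M$. Take $\beta=\beta_1+\beta_2$.
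\end{proof}

Define $Tw=(\psi I(\chi w),\,\delta w,\,(1-\chi)w)$. For each $\sigma$ it is a bounded map
\[
T:H^\sigma(\widehat M)\to Y^\sigma:=H^{\sigma+1/2}(\p SM_1)\oplus H^{\sigma-1}(\widehat M)\oplus H^\sigma(\widehat M).
\]

\begin{Lemma}\label{interior}
If $w$ is a distribution and $Tw\in Y^\sigma$, then $w\in H^\sigma$ and
\begin{equation}\label{apriori}
\|w\|_{H^\sigma}\le C_\sigma\big(\|Tw\|_{Y^\sigma}+\|w\|_{H^{\sigma-1}}\big).
\end{equation}
\end{Lemma}

\begin{proof}
If \eqref{apriori} failed on $H^\sigma$, there would be $w_\nu$ of norm one for which the bracket tends to zero. Theorem \ref{nocancel}(b) and Lemma \ref{elliptic}(b) give $\chi w_\nu\to0$ in $H^\sigma$. As $(1-\chi)w_\nu\to0$ as well, this is a contradiction.

For the regularity statement we use Shneiberg's interpolation argument \cite{Shn}. On each of the two Hilbert scales let $E$ be the positive operator of order one that generates it, and let $J=(1+\epsilon^2E^2)^{1/2}$, $0<\epsilon\le1$. Since $T$ is bounded at levels $\sigma$ and $\sigma\pm1$, the operators $J^\zeta TJ^{-\zeta}$ are bounded at level $\sigma$ for $\operatorname{Re}\zeta=\pm1$, uniformly in $\epsilon$. The three lines theorem and the Schwarz lemma give
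\[
\|J^{-a}TJ^{a}-T\|_{H^\sigma\to Y^\sigma}\le Ca,\qquad 0\le a\le1 .
\]
The same argument with $E$ in place of $J$ shows that $C_\sigma$ is locally bounded in $\sigma$.

Let $w\in H^{\sigma-a}$ and $Tw\in Y^\sigma$. Apply \eqref{apriori} to $J^{-a}w\in H^\sigma$. If $a$ is small, the error $Ca\|J^{-a}w\|_{H^\sigma}$ can be absorbed, and letting $\epsilon\to0$ gives $w\in H^\sigma$. The admissible size of $a$ is locally uniform in $\sigma$. So finitely many such steps prove the lemma.
\end{proof}

\begin{Proposition}\label{stability}
If $w\in\dot{\mathcal D}'$ and $\psi Iw\in H^{\sigma+1/2}$, then there is $\beta\in\dot{\mathcal D}'$ with
\[
\|w-d\beta\|_{H^\sigma}\le C\|\psi Iw\|_{H^{\sigma+1/2}} .
\]
\end{Proposition}

\begin{proof}
Let $S$ be a parametrix of $\delta d$ on $\widehat M$ with kernel supported close to the diagonal. Put $\beta_1=S\delta w$ and $w'=w-d\beta_1$. Both are supported where $\chi=1$. We have $Iw'=Iw$, and $w\mapsto\delta w'$ is smoothing. By Lemma \ref{interior}, $w'\in H^\sigma$.

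On $\Omega=\widehat M\setminus M$ we have $d\beta_1=-w'$. Korn's inequality then gives $\beta_1\in H^{\sigma+1}(\Omega)$ and
\[
\|\beta_1\|_{H^{\sigma+1}(\Omega)}\le C\big(\|w'\|_{H^\sigma}+\|\beta_1\|_{H^\sigma(\Omega)}\big).
\]
This holds for every real $\sigma$. Indeed, $\nabla^m\beta_1$ is a combination of derivatives of order at most $m-1$ of $d\beta_1$ and $\beta_1$ \cite[\S2.2]{Sh}, and a distribution lying in $H^r(\Omega)$ together with its gradient lies in $H^{r+1}(\Omega)$ \cite[Theorem B.2.3]{Ho}.

Let $\beta_2\in H^{\sigma+1}(\widehat M)$ be a bounded extension of $\beta_1|_\Omega$. Then $\beta_1-\beta_2\in\dot{\mathcal D}'$, and
\[
w-d(\beta_1-\beta_2)=w'+d\beta_2\in\dot H^\sigma .
\]
So we may assume that $w\in\dot H^\sigma$. For such $w$, the same construction and \eqref{apriori} give
\[
\operatorname{dist}_{H^\sigma}\big(w,d\dot H^{\sigma+1}\big)\le C\big(\|\psi Iw\|_{H^{\sigma+1/2}}+\|w\|_{H^{\sigma-1}}\big).
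\]
The space $d\dot H^{\sigma+1}$ is closed because $d$ has injective symbol. By Lemma \ref{unique} and elliptic regularity it is the kernel of $\psi I$ on $\dot H^\sigma$. On its orthogonal complement, the usual compactness argument removes the last term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1)$\Rightarrow$(2). A solenoidal $u\in H^s(M)$ annihilates $d\dot H^{1-s}$. By Proposition \ref{stability},
\[
|(w,u)|\le C\|u\|_{H^s}\|\psi Iw\|_{H^{1/2-s}},\qquad w\in\dot H^{-s}.
\]
The Hahn--Banach theorem gives $\varphi\in H^{s-1/2}(\p SM_1)$ with $u=I^*(\psi\varphi)$ on $M$. The restriction $f$ of $\varpi^*(\psi\varphi)$ to $SM$ lies in $H^{s-1/2}$ and solves \eqref{problem}.

(1)$\Rightarrow$(3). Let $\mathsf F$ be the Fr\'echet space of smooth solenoidal tensors on $M$. We must show that $\varphi\mapsto I^*(\psi\varphi)|_M$ maps $C^\infty(\p SM_1)$ onto $\mathsf F$. A continuous linear map of Fr\'echet spaces is onto if the preimage of every bounded set under its transpose is bounded \cite[26.1]{MV}. Each element of $\mathsf F'$ is represented by some $w\in\dot{\mathcal D}'$, and the transpose sends it to $\psi Iw$. Suppose that $\psi Iw$ stays bounded in some $H^{\sigma+1/2}$. By Proposition \ref{stability} the same functionals have representatives bounded in $\dot H^\sigma$, so they form a bounded set.

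Each of (2) and (3) clearly implies (4).

(4)$\Rightarrow$(1). Exhaust $\cU$ by compact sets $\mathcal K_j$. Let $\mathsf Y_j$ be the Hilbert space of invariant $f\in H^{-j}(SM)$ supported in $\mathcal K_j$. By Baire's theorem, for some $j$ the projection of $\{(u,f)\in\mathsf F\times\mathsf Y_j:L_mf=u\}$ to $\mathsf F$ has non-meagre image. By the open mapping theorem there are $C$ and $N$ such that each $u\in\mathsf F$ has a solution with
\begin{equation}\label{baire}
f\in\mathsf Y_j,\qquad\|f\|_{H^{-j}}\le C\|u\|_{C^N}.
\end{equation}

Suppose that $\cU$ is not complete. The covectors conormal to no element of $\mathcal K_j$ then form a nonempty open set, so it contains some $(x,\xi)$ with $x\in M^{int}$. Let $Q$ be an operator of order zero that is elliptic at $(x,\xi)$ and microsupported close to it. The wave front set of $f\in\mathsf Y_j$ lies in the characteristic set of $X$, so $QL_mf$ is smooth. By the closed graph theorem and \eqref{baire},
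\[
\|Qu\|_{H^k}\le C_k\|u\|_{C^N}\qquad\text{for all }k\text{ and all }u\in\mathsf F .
\]
Take for $u$ the solenoidal part of $e^{i\lambda\phi}a$, where $d\phi(x)=\xi$ and $a\in C_c^\infty(M^{int})$ has $a(x)\ne0$ and $\iota_\xi a(x)=0$. In the interior the solenoidal projection is pseudodifferential, and its symbol is the projection onto $\ker\iota_\xi$. So the left side grows like $\lambda^k$, while the right side grows at a polynomial rate independent of $k$. This is a contradiction.

Finally, let $w$ be smooth and solenoidal, with vanishing integrals along the geodesics of a complete $\cU$. Its extension by zero lies in $\dot H^0$. By Lemma \ref{unique} it equals $d\beta$, with $\beta\in\dot H^1$ by ellipticity. Hence $\|w\|^2=(w,d\beta)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{main} with $\cU=SM$ gives (A), (C) and (E), with $f\in H^{-1/2}$ in (C). Restricting $f$ to $\p_+SM$ in (E) gives (D).

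For (B), it suffices by Proposition \ref{stability} and the Hahn--Banach theorem to show that functions in $H^1_0(\p_+SM)$, extended by zero to $\cG$, are bounded in $H^{1/2}(\cG)$. The map $\p SM\to\cG$ has a fold along $S(\p M)$ \cite{PU}. In suitable coordinates it is $(y,\rho)\mapsto(y,\rho^2)$. For $h\in C_c^\infty(0,\infty)$, let $\tilde h(r)=h(\sqrt r)$, extended by zero. The Cauchy--Schwarz inequality gives
\[
\|\tilde h(\cdot+\epsilon)-\tilde h\|_{L^2}^2\le\epsilon^{3/2}\|h'\|^2_{L^2},
\]
which implies the required bound in the normal variable. The tangential derivatives are unchanged.

For the last assertion, note that $\varpi$ immerses each sphere $S_xM\cap\xi^\perp$ in $\cG$, and that these spheres have positive dimension. So each crosses some small hypersurface of $\cG$ transversally. By compactness, finitely many hypersurfaces serve for all covectors over $M$. A thin neighbourhood of their union defines a complete set $\cU$ of arbitrarily small measure.
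\end{proof}

\section{The two-dimensional case}

When $n=2$ the fibres are disconnected and Step 3 of Section 5 is not available. The conclusion fails as well. This follows from the cancellation of singularities discovered by Monard, Stefanov and Uhlmann \cite{MSU}; see \cite{HK} for tensors.

\begin{Proposition}
Let $(M,g)$ be a smooth compact non-trapping surface with strictly convex boundary and a pair of conjugate points in its interior. For each $m$ there is a smooth solenoidal $m$-tensor that is not $L_mf$ for any invariant $f\in\bigcup_kH^{-k}(SM)$.
\end{Proposition}

\begin{proof}
Suppose not. The proof of \eqref{baire} applies with $\cU=SM$. Over $M^{int}$, an invariant $f\in H^{-j}$ is $\varpi^*\varphi$ with $\varphi\in H^{-j}_{loc}$. Hence, for smooth solenoidal $u$ and smooth $w$ supported in a fixed compact subset of $M^{int}$,
\begin{equation}\label{twod}
|(u,w)|\le C\|u\|_{C^N}\|Iw\|_{H^j}.
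\end{equation}

Let $z_i=(x_i,v_i,\xi_i)$, $i=1,2$, be distinct sheets over a point $p$, with $x_i\in M^{int}$. Then $(x_1,\xi_1)\neq(x_2,\xi_2)$, since there are no closed geodesics. Extend $v_i^\flat$ to a $1$-form $e_i$. The maps $a\mapsto F_{z_i}(a\,e_i^{\otimes m})$ are elliptic Fourier integral operators associated with canonical graphs.

Let $w_1=a_1e_1^{\otimes m}$, where $a_1$ is a normalized coherent state of frequency $\lambda$ at $(x_1,\xi_1)$. A parametrix for the second map gives a polynomially bounded $w_2=a_2e_2^{\otimes m}$, concentrated on the ray of $(x_2,\xi_2)$, such that $I(w_1+w_2)=O(\lambda^{-\infty})$ near $p$. Reversing a geodesic multiplies $I$ by $(-1)^m$, so the same holds near $\kappa(\bar z_1)$. No other point of $\cP$ contributes.

Let $u$ be the solenoidal part of $w_1$. Then $(u,w_1)\ge c>0$, $(u,w_2)=O(\lambda^{-\infty})$, and $\|u\|_{C^N}$ grows polynomially. This contradicts \eqref{twod} for $w=w_1+w_2$.
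\end{proof}

By \cite{TT}, statement (A) holds on all these surfaces. Hence on them (A) does not imply (E), even if the metric is analytic.

\end{document}
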